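\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,parskip}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{ex}{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\T}{\mathbb T}
\newcommand{\bb}{\mathfrak b}
\newcommand{\G}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\Es}{\operatorname{Es}}
\let\Im\undefined \DeclareMathOperator{\Im}{Im}
\let\Re\undefined \DeclareMathOperator{\Re}{Re}

\begin{document}
\title{On the spectral type of critical trees and uniform spanning forests}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the adjacency operator and the Laplacian on random trees with one end. There is no potential, so all disorder lies in the geometry. The spectrum is shown to be almost surely pure point for critical Galton--Watson trees conditioned to survive, which include the local limit of uniform random trees. The same is shown for the uniform spanning forest of $\Z^d$ in every dimension $d\ge3$. Both results follow from a localization criterion that needs independent randomness only on a sparse part of the tree and restricts the remainder only through its size.
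\end{abstract}
\maketitle

\section{Introduction}

This paper determines the spectral type of some basic random trees with one end. Such a tree is a ray with a finite tree, called a bush, attached to each of its vertices.

Our first result concerns independent bushes. It gives pure point spectrum at all energies for Kesten's tree, the critical Galton--Watson tree conditioned to survive, under an $L\log L$ condition on the offspring law. Special cases are the local limit of uniform labelled trees and the incipient infinite cluster of a regular tree. Our second result gives the same conclusion for the uniform spanning forest of $\Z^d$, $d\ge3$, where the bushes are neither independent nor stationary along the ray.

We now describe how these results relate to earlier work.

Large random trees have many finitely supported eigenfunctions, and their limiting eigenvalue distribution has a dense set of atoms; see Golinelli \cite{Go}, Bhamidi/Evans/Sen \cite{BES} and Salez \cite{Sa}. This leaves room for continuous spectrum. Bordenave/Sen/Vir\'ag \cite{BSV} showed that the expected spectral measure of a unimodular tree with at least two ends has a continuous part. They point to the local limit of uniform trees as a natural example that their method does not reach. Supercritical Galton--Watson trees can have absolutely continuous spectrum \cite{Ke,AB}, and we refer to \cite{BO} for recent work on percolation on trees. For the one-ended trees considered here the spectral type has, to our knowledge, been open.

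Localization is known for random potentials on certain trees of finite dimension \cite{Br} and for spherically symmetric random trees \cite{DFS}. On the line it is known for singular distributions, starting with Carmona/Klein/Martinelli \cite{CKM}. Later proofs are in \cite{B7,JZ}, and non-stationary versions are in \cite{GK,Hu}. Our trees also reduce to an equation on the line, but its potential is a random rational function of the energy. For the limit of uniform trees, this potential is infinite with positive probability at a dense set of energies. The bounds and moment conditions required in the works just quoted therefore fail on every energy interval.

Our proof needs no moment of the potential and no Lyapunov exponent for the full equation. It has three steps. First, at a fixed energy, solutions coming from the left and from the right are exponentially unlikely to stay parallel, whatever lies between the random parts of the tree. Secondly, parallelism passes from a real energy to a nearby complex one, even across poles. This is a boundary version of the contraction property of the tree recursion in the hyperbolic metric, which is used in \cite{FHS,KLW} to obtain absolutely continuous spectrum. Thirdly, an eigenvalue of one finite piece serves as the fixed energy for a disjoint piece. This is the familiar elimination of double resonances \cite{DK,B7,JZ}. Exposing independent coins by conditioning is also a known device \cite{AGKW,DGK}.

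Section~\ref{s:results} introduces the models and states the results. Section~\ref{s:rec} contains the deterministic estimates, and Section~\ref{s:words} the estimate at fixed energy. They are combined in Section~\ref{s:decay}. Section~\ref{s:usf} locates independent coins in the spanning forest. The theorems are proven in the last section.

\section{Models and Results}\label{s:results}

Let $\T$ be a locally finite tree with root $o$ and one end, so that there is exactly one infinite self-avoiding path $o=x_0,x_1,\dots$. We call it the \emph{ray}. After deleting its edges, the component of $x_t$ is a finite tree $\bb_t$ rooted at $x_t$, the \emph{bush} at $x_t$. The descendants of $x_t$ are the vertices of $\bb_0,\dots,\bb_t$.

Fix $\theta\in\{0,1\}$ and consider
\[
(Hu)(x)=\sum_{y\sim x}u(y)-\theta\deg(x)u(x).
\]
This is the adjacency operator for $\theta=0$ and the Laplacian for $\theta=1$. It differs from a direct sum of finite matrices by the adjacency operator of the ray, which is bounded. Hence it is essentially self-adjoint on the finitely supported functions. For a set $F$ of vertices, $H_F$ is the compression of $H$ to $\ell^2(F)$ and $\|u\|_F$ is the norm in $\ell^2(F)$.

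For $y$ off the ray let $\T_y$ be the finite subtree consisting of $y$ and its descendants, and set $\Gamma_y(z)=\langle\delta_y,(z-H_{\T_y})^{-1}\delta_y\rangle$. The \emph{potential} of a bush $\bb$ sitting at $x=x_t$, $t\ge1$, is the rational function
\[
X_\bb(z)=-\theta\deg(x)+\sum_{y\in\bb,\ y\sim x}\Gamma_y(z).
\]
It depends only on the shape of $\bb$.

We first consider independent random bushes and impose two conditions.
\begin{itemize}
\item[(B1)] $\sum_t\PP(|\bb_t|>e^{\eps t})<\infty$ for every $\eps>0$ \emph{(subexponential size)}.
\item[(B2)] There are shapes $\bb^0,\bb^1$ with $X_{\bb^0}\not\equiv X_{\bb^1}$ and $c>0$ such that $\PP(\bb_t=\bb^i)\ge c$ for $i=0,1$ and all $t\ge1$ \emph{(non-degeneracy)}.
\end{itemize}

\begin{ex}
Let $(p_k)$ be an offspring law with mean one, $p_1<1$ and $\sum_{k\ge1} p_k\,k\log k<\infty$. In \emph{Kesten's tree} \cite{Kes} the bushes are independent. The root of a bush has $k-1$ children with probability $kp_k$, and each child carries an independent Galton--Watson tree. The Poisson law gives the local limit of uniform labelled trees \cite{Gr}, also called the skeleton tree. Binomial laws give the incipient infinite cluster of a regular tree.
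\end{ex}

\begin{thm}\label{main1}
Let the bushes be independent and satisfy {\rm(B1)} and {\rm(B2)}. Then almost surely $H$ has pure point spectrum, and every eigenfunction $u$ with transcendental eigenvalue satisfies $\|u\|_{\bb_t}\le Ce^{-ct}$ for some $C,c>0$. In particular, this holds for Kesten's tree.
\end{thm}

Next we turn to the \emph{uniform spanning forest} of $\Z^d$. It is the weak limit of uniform spanning trees on finite boxes with wired boundary, and the limit does not depend on the exhaustion \cite[Chapter~10]{LP}. It is a single tree for $d\le4$ and has infinitely many trees for $d\ge5$. We let $H$ act on $\ell^2(\Z^d)$ as the direct sum over the trees.

\begin{thm}\label{main2}
Let $d\ge3$. Almost surely $H$ has pure point spectrum on the uniform spanning forest of $\Z^d$. There is $\alpha=\alpha(d)>0$ such that, on each tree, every eigenfunction $u$ with transcendental eigenvalue satisfies $|u(x)|\le C\exp(-|x|^\alpha)$ for some $C$.
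\end{thm}

\textbf{Remarks.} (a) The statements on the spectral type cover all energies. Algebraic eigenvalues, which include those of all finitely supported eigenfunctions, are left out only in the decay estimates. We do not determine how the spectral weight is divided between the two kinds of eigenvalues.

(b) On the full lattice $\Z^d$, $d\ge3$, a weak uniformly distributed potential leaves an interval of absolutely continuous spectrum \cite{OA}. Theorem~\ref{main2} shows that passing to the spanning forest leaves none.

Both theorems rest on one criterion. A \emph{switch} consists of two shapes $\bb^0,\bb^1$ with $X_{\bb^0}\not\equiv X_{\bb^1}$ and a number $\nu\in\{0,1\}$. A \emph{random word} of length $\ell$ is a string of $\ell$ independent fair choices between $\bb^0$ and $\bb^1$. If $\nu=1$, each choice is followed by a trivial bush, that is, a single vertex. For a random tree and a given switch we consider the following condition.
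\begin{itemize}
\item[(S$_\ell$)] There are a $\sigma$-algebra $\G$ and $\G$-measurable integers $0\le t_1<t_2<\cdots$ with $t_{k+1}-t_k\ge(1+\nu)\ell$ such that, given $\G$, the strings of $(1+\nu)\ell$ bushes starting at the vertices $x_{t_k+1}$ are independent random words of length $\ell$. All other bushes are $\G$-measurable. Almost surely $x_{t_n}$ has $e^{o(n)}$ descendants.
\end{itemize}

\begin{thm}\label{main3}
Suppose that, for some switch, {\rm(S$_\ell$)} holds for every $\ell$. Then almost surely $H$ has pure point spectrum. Moreover, for every eigenfunction $u$ with transcendental eigenvalue there are $\ell$ and $C$ such that, with the $t_n$ from {\rm(S$_\ell$)},
\[
\sum_{t>t_n}\|u\|_{\bb_t}^2\le Ce^{-n/1000},\qquad n\ge1 .
\]
\end{thm}

\section{The recursion along the ray}\label{s:rec}

In this section the tree is deterministic. A \emph{solution} at energy $z$ is a function with $Hu=zu$ pointwise, not necessarily in $\ell^2$.

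\subsection{Transfer matrices}
Let $z$ be non-real or transcendental. Then $z$ is not an eigenvalue of any finite matrix $H_F$. For a child $y$ of $x_t$ in $\bb_t$, a solution equals $u(x_t)(z-H_{\T_y})^{-1}\delta_y$ on $\T_y$. Writing $U^t=(u(x_{t+1}),u(x_t))^{\top}$, we get
\begin{equation}\label{e:transfer}
U^t=S\big(z-X_{\bb_t}(z)\big)U^{t-1},\qquad S(a)=\begin{pmatrix}a&-1\\1&0\end{pmatrix},\qquad t\ge1.
\end{equation}
So a solution on $\T$ is determined by $u(o)$, which can be prescribed freely. Likewise, any vector $U^t$ determines a solution on the bushes $\bb_1,\dots,\bb_t$.

We also need a way to tell potentials apart. If $y$ has $c$ children and $h=-\theta\deg(y)$, then
\begin{equation}\label{e:moments}
\Gamma_y(z)=z^{-1}+hz^{-2}+(h^2+c)z^{-3}+O(z^{-4}),\qquad z\to\infty .
\end{equation}
Thus $\Gamma_y$ determines the number of children of $y$.

\subsection{Comparison of real and complex energies}
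For nonzero $U,V\in\C^2$ let
\[
\delta(U,V)=\frac{|\det(U,V)|}{\|U\|\,\|V\|},\qquad J(V)=\Im(V_1\overline{V_2}),\qquad Q(U,V)=\frac{|\det(U,V)|^2}{|J(V)|},
\]
the last one for $J(V)\ne0$. The function $\delta$ is the chordal metric on the complex projective line. For real $U$, the level sets of $Q(U,\cdot)$ are the horocycles at $U$.

\begin{lemma}\label{l:horo}{\rm(Horocycle estimate)}
Let $u$ be a real solution at energy $E$. Let $\tau=\Im z>0$ and $|\Re z-E|\le\tau$.
\begin{itemize}
\item[(1.)] If $v\ne0$ is a solution on $\T$ at energy $z$ and $F=\bb_0\cup\dots\cup\bb_t$, then $Q(U^t,V^t)\le2\tau\|u\|_F^2$.
\item[(2.)] If $v$ is a solution at energy $z$ on $F=\bb_{s+1}\cup\dots\cup\bb_t$ and $J(V^t)<0$, then $Q(U^s,V^s)\le Q(U^t,V^t)+2\tau\|u\|_F^2$.
\item[(3.)] For real $U\neq0$ we have $\delta(U,V)\le Q(U,V)/\|U\|^2$.
\end{itemize}
\end{lemma}
\begin{proof}
Summing $uHv-vHu$ and $\bar vHv-vH\bar v$ over $F=\bb_{s+1}\cup\dots\cup\bb_t$ gives
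\[
\det(V^t,U^t)-\det(V^s,U^s)=(z-E)\sum_Fuv,\qquad J(V^t)-J(V^s)=\tau\|v\|_F^2 .
\]
In case (2.) it follows that $|J(V^s)|=|J(V^t)|+\tau\|v\|_F^2$. By the Cauchy--Schwarz inequality and $|z-E|^2\le2\tau^2$,
\begin{align*}
|\det(U^s,V^s)|^2&\le\big(|\det(U^t,V^t)|+|z-E|\,\|u\|_F\|v\|_F\big)^2\\
&\le\big(Q(U^t,V^t)+2\tau\|u\|_F^2\big)\big(|J(V^t)|+\tau\|v\|_F^2\big).
\end{align*}
This is (2.). In case (1.) the same identities hold without the terms at $s$, and the claim follows in the same way.

For (3.), real rotations preserve all quantities, so we may assume $U=(r,0)^\top$. Then $|J(V)|\le\|V\|\,|V_2|$ gives $Q\ge r^2|V_2|/\|V\|=r^2\delta$.
\end{proof}

\subsection{Resonances of finite pieces}
Let $F=\bb_{s+1}\cup\dots\cup\bb_t$ with $t\ge s+2$, or $F=\bb_0\cup\dots\cup\bb_t$. Let $\Pi$ be the projection onto the vertices of $F$ that have a neighbor outside $F$. We call the eigenvalues of $H_F-i\Pi$ the \emph{resonances} of $F$. If $F$ contains the root, we read $U^s$ as $0$.

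\begin{lemma}\label{l:res}{\rm(Resonances)}
Let $E$ be real and transcendental, let $u$ be a real solution at energy $E$ that does not vanish identically on $F$, and let $N=|F|$. Put $r^2=\|U^s\|^2+\|U^t\|^2$. Then
\begin{itemize}
\item[(1.)] some resonance $\zeta$ of $F$ satisfies $|\zeta-E|\le Nr^2/\|u\|_F^2$,
\item[(2.)] $r^2\ge(10N)^{-5N^2}\|u\|_F^2$.
\end{itemize}
\end{lemma}
\begin{proof}
The matrix $B=H_F-i\Pi$ has entries in $\Z[i]$, so $R=(B-E)^{-1}$ exists. The vector $f=(B-E)u$ satisfies $f=\Pi f$ and $\|f\|=r$. Since $R-R^*=2iR\Pi R^*$,
\[
\|u\|_F^2\le r^2\operatorname{tr}(R\Pi R^*)=r^2\Im\operatorname{tr}R=r^2\sum_\zeta\frac{|\Im\zeta|}{|\zeta-E|^2},
\]
where the sum runs over the $N$ resonances. Each term is at most $1/|\zeta-E|$, which gives (1.).

Each nonzero term is also at most $1/|\Im\zeta|$. The resonances and their complex conjugates are the roots of a monic integer polynomial of degree $2N$, and they have modulus at most $\|B\|\le2N+3$. Their differences are therefore the roots of a monic integer polynomial of degree $4N^2$, and they have modulus at most $10N$. The product of the nonzero differences is a nonzero integer. Hence $2|\Im\zeta|\ge(10N)^{-4N^2}$ whenever $\Im\zeta\ne0$, and (2.) follows.
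\end{proof}

\section{Random words}\label{s:words}

Throughout this section a switch is fixed. We write $g(z)$ for the product of the matrices \eqref{e:transfer} over a random word of length $\ell$.

\subsection{Expansion by one word}
We use Furstenberg's theorem in the following form \cite[Theorem II.4.1 and Corollary III.3.4]{BL}. Let $Y_1,Y_2,\dots$ be independent and identically distributed in $SL_2(\R)$, with finitely many values. Assume that the group generated by these values is unbounded and preserves no finite nonempty set of lines. Then $\ell^{-1}\log\|Y_\ell\cdots Y_1v\|$ converges in probability to a positive constant, uniformly in unit vectors $v\in\R^2$.

\begin{lemma}\label{l:exp}{\rm(Expansion)}
For every transcendental $E_0\in\R$ there are $\ell\ge2$, an open disc $\mathcal U$ centered at $E_0$ and $\Lambda<\infty$ such that, for $z\in\mathcal U$ and $v\in\C^2$, we have $\|g(z)\|\le\Lambda$ and
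\[
\PP\big(\|g(z)v\|\ge2\|v\|\big)\ge\tfrac34,\qquad \PP\big(\|g(z)^{-1}v\|\ge2\|v\|\big)\ge\tfrac34 .
\]
\end{lemma}
\begin{proof}
The $X_{\bb^i}$ are distinct rational functions over $\mathbb Q$. So the numbers $a_i=E_0-X_{\bb^i}(E_0)$ are finite and distinct. The matrix $g(E_0)$ is a product of $\ell$ fair choices between $C_i=S(E_0+2\theta)^\nu S(a_i)$, $i=0,1$. Now
\[
C_0^{-1}C_1=\begin{pmatrix}1&0\\a_0-a_1&1\end{pmatrix}
\]
generates an unbounded group, under which only the line $\R e_2$ has a finite orbit. This line is not fixed by $C_0$, because $E_0+2\theta\ne0$. So Furstenberg's theorem applies to the $C_i$ and to their inverses.

Choose $\ell\ge2$ such that, for every real $v$, each of the events $\|g(E_0)^{\pm1}v\|\ge4\|v\|$ has probability at least $3/4$. For complex $v$ apply this to the longer of $\Re v$ and $\Im v$, which gives the factor $4/\sqrt2>2$. There are only finitely many words of length $\ell$, so the claim follows by continuity in $z$.
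\end{proof}

\subsection{Solutions from the two sides}
Fix $E_0,\ell,\mathcal U,\Lambda$ as in Lemma~\ref{l:exp}, assume (S$_\ell$), and condition on $\G$. We cut the tree into the pieces
\[
P_0=\bb_0\cup\dots\cup\bb_{t_1},\qquad P_k=\bb_{t_k+1}\cup\dots\cup\bb_{t_{k+1}},\quad k\ge1,
\]
and write $P_{[a,b)}=P_a\cup\dots\cup P_{b-1}$. For a solution $v$ we abbreviate $V_k=V^{t_k}$. Then
\[
V_{k+1}=M_k(z)g_k(z)V_k ,
\]
where $g_k$ belongs to the $k$-th word and $M_k(z)\in SL_2(\C)$ is deterministic. We have no bound on $M_k$, and the next lemma needs none.

\begin{lemma}\label{l:two}{\rm(Transversality)}
Let $z\in\mathcal U$ with $\Im z>0$, and let $1\le a<b$. Fix nonzero vectors $V_a^-$ and $V_b^+$. Propagate the first forwards and the second backwards through $P_{[a,b)}$ at energy $z$. Then
\[
\PP\big(\delta(V_k^-,V_k^+)\le1/\Lambda\text{ for all }a<k<b\big)\le2e^{-(b-a-1)/8}.
\]
\end{lemma}
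\begin{proof}
For $a<k<b$ consider the events
\[
A_k^-=\{\|g_kV_k^-\|\ge2\|V_k^-\|\},\qquad A_k^+=\{\|V_k^+\|\ge2\|g_kV_k^+\|\}.
\]
The vector $V_k^-$ depends only on the words before the $k$-th. Given these words, $A_k^-$ has probability at least $3/4$ by Lemma~\ref{l:exp}. The vector $g_kV_k^+=M_k^{-1}V_{k+1}^+$ depends only on the words after the $k$-th. Given these words, $A_k^+$ has probability at least $3/4$.

Compare each family with independent trials and apply Hoeffding's inequality. With probability at least $1-2e^{-(b-a-1)/8}$, more than half of the $A_k^-$ and more than half of the $A_k^+$ occur. Then both occur for some $k$.

For this $k$ let $p,q$ be unit vectors along $V_k^-,V_k^+$. Write $p=\beta q+q'$ with $q'\perp q$, so that $|\beta|\le1$ and $\|q'\|=\delta(p,q)$. We get $2\le\|g_kp\|\le\frac12+\Lambda\delta(p,q)$, and hence $\delta(p,q)>1/\Lambda$.
\end{proof}

\section{Decay of solutions}\label{s:decay}

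We keep the setting of the previous subsection. Let $I$ be the middle half of the interval $\mathcal U\cap\R$ and let $\kappa=1/1000$. Changing the words changes $|P_{[0,n+1)}|$ by $O(n)$ at most. So there is a deterministic increasing sequence $N_n=e^{o(n)}$ with $|P_{[0,n+1)}|\le N_n$ for all choices of the words.

For a real solution $u$ put $r_k=\|U_k\|$ and $r_0=0$. We call $u$ \emph{$n$-tame} if its energy is transcendental and lies in $I$, and
\[
\|u\|_{P_0}=1,\qquad\|u\|^2_{P_{[0,n+1)}}\le e^{\kappa n}.
\]

\subsection{Exclusion of double resonances}

\begin{prop}\label{p:double}
Almost surely the following holds for all large $n$. There are no $n$-tame solution $u$ and indices $1\le a<b\le n$, $0\le a'<b'\le n$ such that, with $\rho=\max(r_b,r_{a'},r_{b'})$,
\begin{itemize}
\item[(i)] $b-a\ge n/10$, and $r_k\ge e^{-\kappa n}\rho$ for $a<k<b$,
\item[(ii)] $F=P_{[a',b')}$ is disjoint from $P_{[a,b)}$, and $\|u\|_F^2\ge e^{-\kappa n}$.
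\end{itemize}
\end{prop}
\begin{proof}
Suppose that such a solution exists at energy $E$, with $n$ large, and write $N=N_n$. We replace $E$ and the direction of $U_b$ by elements of a short list that does not depend on the words in $P_{[a,b)}$.

\emph{Step 1: The list.} Tameness and Lemma~\ref{l:res}~(2.), applied to $P_{[0,b)}$, give
\[
(10N)^{-5N^2}\le\rho^2\le e^{\kappa n}.
\]
Choose $p\in\Z$ with $2^p\le\rho^2<2^{p+1}$. There are only $e^{o(n)}$ possible values of $p$. Set
\[
\tau=2^pe^{-4\kappa n},\qquad\eps=e^{-3\kappa n}.
\]
By Lemma~\ref{l:res}~(1.) and (ii), some resonance $\zeta$ of $F$ satisfies
\[
|\zeta-E|\le2N\rho^2e^{\kappa n}\le4N\tau e^{5\kappa n}.
\]
So there is an integer $m$ with $|m|\le5Ne^{5\kappa n}$ such that
\[
z=\Re\zeta+\tau(m+i)
\]
satisfies $|\Re z-E|\le\tau$. Since $\tau\le e^{-3\kappa n}$, we have $z\in\mathcal U$. Finally, write $U_b=r_b(\cos\varphi_0,\sin\varphi_0)^\top$ with $\varphi_0\in[0,2\pi)$, and choose $\varphi\in\eps\Z\cap[0,2\pi]$ with $|\varphi-\varphi_0|\le\eps$.

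\emph{Step 2: Two nearly parallel solutions.} Let $v^-$ be the solution at energy $z$ with $v^-(o)=1$. Let $v^+$ be the solution at energy $z$ obtained by propagating
\[
V_b^+=\big(\cos(\varphi+i\eps),\sin(\varphi+i\eps)\big)^\top
\]
backwards. We have $J(V_b^+)=-\frac12\sinh2\eps\le-\eps$ and
\[
|\det(U_b,V_b^+)|^2=r_b^2\big(\sin^2(\varphi-\varphi_0)+\sinh^2\eps\big)\le3\eps^2r_b^2 .
\]
Hence $Q(U_b,V_b^+)\le3\eps\rho^2$. Also $2\tau e^{\kappa n}\le2\eps\rho^2$. For $a<k<b$, parts (1.) and (2.) of Lemma~\ref{l:horo} now give
\[
Q(U_k,V_k^-)\le2\eps\rho^2,\qquad Q(U_k,V_k^+)\le5\eps\rho^2 .
\]
By part (3.), condition (i) and the triangle inequality,
\begin{equation}\label{e:parallel}
\delta(V_k^-,V_k^+)\le7\eps e^{2\kappa n}=7e^{-\kappa n}\le1/\Lambda,\qquad a<k<b .
\end{equation}

\emph{Step 3: Counting.} Fix $a,b,a',b'$ and condition on all words outside $P_{[a,b)}$. This determines the resonances of $F$. For each choice of $(\zeta,p,m,\varphi)$ with $z\in\mathcal U$ it also determines $z$, $V_a^-$ and $V_b^+$. By Lemma~\ref{l:two}, the event \eqref{e:parallel} then has conditional probability at most $3e^{-n/80}$.

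There are at most $n^4$ choices of indices, $N$ of $\zeta$, $e^{o(n)}$ of $p$, $e^{5\kappa n+o(n)}$ of $m$ and $8e^{3\kappa n}$ of $\varphi$. The total probability is thus at most $\exp(8\kappa n-n/80+o(n))$. This is summable because $8\kappa<1/80$, and the Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Subexponential solutions decay}

\begin{prop}\label{p:decay}
Almost surely, every real solution $u$ at a transcendental energy in $I$ with $\|u\|_{P_{[0,n+1)}}\le e^{o(n)}$ satisfies $\|u\|_{P_k}^2\le Ce^{-\kappa k}$ for some $C$ and all $k$.
\end{prop}
\begin{proof}
We work on the event of Proposition~\ref{p:double}. If $u\ne0$, then $u(o)\ne0$, and we normalize $\|u\|_{P_0}=1$. Then $u$ is $n$-tame for all large $n$, and $r_l>0$ for all $l\ge1$. Let $k$ be large and let $i$ minimize $r_l$ over $1\le l\le k$.

\emph{Claim 1: There is $j>k$ with $r_j\le r_i$.}\\
Otherwise $r_l\ge r_i$ for all $l\ge1$. For large $n$ take $(a,b)=(i,n)$ and $(a',b')=(0,i)$. Then $\rho=r_n\le e^{o(n)}$, while $r_i>0$ is fixed. So (i) and (ii) hold, which is impossible.

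Let $j$ be the smallest such index and put $n=j$. Then $r_l\ge r_i\ge r_j$ for $1\le l<j$.

\emph{Claim 2: $i>9n/10$.}\\
Otherwise (i) and (ii) hold with $(a,b)=(i,j)$, $(a',b')=(0,i)$ and $\rho=r_i$.

Now take $(a,b)=(1,i)$ and $(a',b')=(i,j)$. Again $\rho=r_i$, and (i) holds by Claim~2. Therefore (ii) fails, that is, $\|u\|^2_{P_{[i,j)}}<e^{-\kappa j}$. Since $i\le k<j$, we obtain $\|u\|_{P_k}^2<e^{-\kappa k}$.
\end{proof}

\section{Words in the uniform spanning forest}\label{s:usf}

In this section $d\ge3$, and $\T$ is the tree of the origin $o$. Our aim is to verify (S$_\ell$). Constants may depend on $d$ and $\ell$. We use two known facts.

\begin{itemize}
\item[(F1)] Almost surely every tree of the forest has one end. The descendants of a given vertex have Euclidean diameter greater than $t$ with probability at most $Ct^{-(1/2-1/d)}$ \cite[Theorem~4.1]{LMS}.
\item[(F2)] In a finite box $D\ni o$ with wired boundary, the path from $o$ to the boundary in the uniform spanning tree is a loop-erased random walk \cite[Chapter~4]{LP}. It begins with a given self-avoiding path $\gamma=(\gamma_0,\dots,\gamma_n)$ in $D$, $\gamma_0=o$, with probability
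\[
\pi_D(\gamma)=(2d)^{-n}\,\Es_D(\gamma)\prod_{j=0}^nG_{D\setminus\{\gamma_0,\dots,\gamma_{j-1}\}}(\gamma_j,\gamma_j).
\]
Here $G_A$ is the Green function of simple random walk killed on leaving $A$, and $\Es_D(\gamma)$ is the probability that the walk from $\gamma_n$ leaves $D$ before it returns to $\gamma$; see \cite{LL}.
\end{itemize}

As $D\uparrow\Z^d$, the number $\pi_D(\gamma)$ converges to the probability $\pi(\gamma)$ that the ray begins with $\gamma$. Indeed, the latter event is a disjoint union of cylinder events, one for each possible finite tree of descendants of $\gamma_{n-1}$. This gives $\liminf\pi_D(\gamma)\ge\pi(\gamma)$, and both sides sum to one over the paths with $n$ steps.

\subsection{A path that encloses a strip}
Consider the box
\[
\mathcal B=\{-1,\dots,2\ell+1\}\times\{0,\dots,4\}\times\{-1,0,1\}^{d-2}.
\]
It consists of an odd number of rectangular layers. In the central layer, where the last $d-2$ coordinates vanish, let $\Sigma=\{1,\dots,2\ell\}\times\{1,2\}$. The path made of straight segments
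\begin{align*}
(-1,0)&\to(2\ell+1,0)\to(2\ell+1,3)\to(0,3)\to(0,1)\\
&\to(-1,1)\to(-1,4)\to(2\ell+1,4)
\end{align*}
visits each vertex of this layer outside $\Sigma$ exactly once. Every other layer can be swept row by row between the same two corners.

Order the layers so that consecutive ones are adjacent, and traverse them in alternating directions, starting at the corner $(-1,0)$. If the central layer has to be entered at the opposite corner, rotate the picture in that layer, including $\Sigma$, by a half turn; the coordinates used below then refer to the picture before rotation. We obtain a self-avoiding path $\omega$ with vertex set $\mathcal B\setminus\Sigma$. It starts with minimal and ends with maximal first coordinate. All lattice neighbors of $\Sigma$ and of the segment $(2\ell,3),\dots,(1,3)$ lie in $\mathcal B$.

Let $\gamma$ be a self-avoiding path from $o$, stopped at its first vertex $y$ with $\|y\|_\infty=R$. Up to a lattice symmetry, chosen by a fixed rule, $y_1=R$. Translate $\mathcal B$ so that $\omega$ starts at $y+e_1$, and write $\gamma\omega$ for the concatenation.

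\begin{lemma}\label{l:follow}
There is $c>0$, independent of $R$ and $\gamma$, with $\pi(\gamma\omega)\ge c\,\pi(\gamma)$.
\end{lemma}
\begin{proof}
We use a reflection argument that is standard for loop-erased walks; compare \cite{Ma}. Let $K$ be the largest first coordinate in $\mathcal B$, so that $\gamma\cup\mathcal B\subset\{x_1\le K\}$. Let $D$ be a large box that is symmetric about the hyperplane $\{x_1=K+1\}$. The Green function factors in (F2) are at least one. So it suffices to prove $\Es_D(\gamma\omega)\ge c\Es_D(\gamma)$.

Let $h(x)$ be the probability that the walk from $x$ leaves $D$ before it hits $\gamma\cup\mathcal B$. From any point of $\mathcal B$ the walk reaches $y$ in a bounded number of steps with probability bounded below. The walk from $y$ therefore makes a bounded expected number of visits to $\mathcal B$ before it returns to $\gamma$. Decomposing at the last visit to $\mathcal B\cup\{y\}$, we find a neighbor $x$ of this set with
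\[
\Es_D(\gamma)\le Ch(x).
\]
Let $\bar x$ be the mirror image of $x$ in the hyperplane. Couple the walks from $x$ and $\bar x$ by reflection until they meet on the hyperplane, and let them move together afterwards. They leave $D$ at the same time. Before they meet, the second walk stays in $\{x_1>K+1\}$. Hence $h(x)\le h(\bar x)$.

Finally, the walk from the end of $\omega$ steps into $\{x_1\ge K+1\}$ and reaches $\bar x$ within this half space with probability bounded below. Thus $\Es_D(\gamma\omega)\ge c\,h(\bar x)$.
\end{proof}

\subsection{Independent coins}

\begin{prop}\label{p:usf}
There is a switch for which $\T$ satisfies {\rm(S$_\ell$)} for every $\ell$. Moreover, with $A=7(d+1)$, almost surely all descendants of $x_{t_n}$ lie within distance $O(n^A)$ of the origin.
\end{prop}
\begin{proof}
For $m\ge1$ stop the ray when it first reaches sup-norm $m(2\ell+10)$. Call trial $m$ \emph{successful} if the ray then follows the corresponding copy of $\omega$. This is decided before trial $m+1$ begins. By Lemma~\ref{l:follow}, each trial has conditional probability of success at least $c$. So almost surely the successful trials have positive lower density.

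In a successful trial the strip $\Sigma$ is enclosed by the ray. The forest edges touching $\Sigma$ then form a spanning tree of $\Sigma$ with its exterior wired. Replacing this tree by any other one preserves the uniform measure in every large box, hence the limit measure, and it does not change the ray. Consequently, given the ray and all edges that touch none of these strips, the configurations in the strips are independent and uniform.

Divide $\Sigma$ into the squares $\{2s-1,2s\}\times\{1,2\}$, $1\le s\le\ell$. Call the strip \emph{active} if the forest edges touching it are exactly three sides of each square and the edges from $(2s,2)$ to $(2s,3)$. The strips are active independently, with a fixed positive probability. So the trials with active strips also have positive lower density. Let $\G$ be generated by the ray, the list of active strips, and all edges that do not touch an active strip. Given $\G$, the missing sides of the squares in the active strips are independent and uniform.

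Consider the ray segment $(2\ell,3),\dots,(1,3)$ of an active strip. All its lattice neighbors lie on the ray or in $\Sigma$. So the bushes at the vertices $(2s-1,3)$ are trivial, and the bush at $(2s,3)$ consists of this vertex and the $s$-th square. Its root has the single child $y=(2s,2)$. If the missing side contains $y$, then $y$ has one child and the bush has a shape $\bb^0$. Otherwise $y$ has two children and the bush has a shape $\bb^1$. Both cases have probability $1/2$, and $X_{\bb^0}\not\equiv X_{\bb^1}$ by \eqref{e:moments}. The segment therefore carries a random word of length $\ell$ with $\nu=1$. Define $t_k$ by letting the $k$-th such word start at $x_{t_k+1}$. All other bushes are $\G$-measurable.

By the positive density, $\|x_{t_n}\|_\infty=O(n)$ almost surely. By (F1), the probability that some vertex in $[-R,R]^d$ has descendants of diameter greater than $R^A$ is at most $CR^{d-A/6}$. This is summable in $R$. Hence the descendants of $x_{t_n}$ lie within distance $O(n^A)$ of the origin, and in particular their number is $e^{o(n)}$.
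\end{proof}

\section{Proof of the theorems}

We begin with the general criterion and then apply it to the two models.

\begin{proof}[Proof of Theorem~\ref{main3}]
Countably many of the intervals $I$ from Section~\ref{s:decay} cover the transcendental real numbers. The algebraic numbers are countable and so carry no continuous spectrum. It thus suffices to treat one interval $I$, with its $\ell$. We condition on $\G$ and work on the event of Proposition~\ref{p:decay}.

We recall the standard construction of generalized eigenfunctions. Put $w(x)=(k+1)^{-2}N_k^{-1}$ for $x\in P_k$, so that $\sum_xw(x)<\infty$. Let $\mu_{xy}$ be the spectral measures of $H$ for the vectors $\delta_x,\delta_y$, and let $\mu=\sum_xw(x)\mu_{xx}$. The densities $m_{xy}=d\mu_{xy}/d\mu$ are real, and $\mu$-almost everywhere they satisfy
\[
m_{xy}^2\le m_{xx}m_{yy},\qquad\sum_xw(x)m_{xx}=1 .
\]
For $\mu$-almost every $E$ we may choose $y$ with $m_{yy}(E)>0$. Then $u(x)=m_{xy}(E)$ is a nonzero real solution at energy $E$ with $\sum_xw(x)u(x)^2<\infty$. In particular,
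\[
\|u\|^2_{P_{[0,n+1)}}\le C(n+1)^2N_n=e^{o(n)}.
\]
If $E\in I$ is transcendental, Proposition~\ref{p:decay} shows that $u\in\ell^2$. By essential self-adjointness, $E$ is then an eigenvalue of $H$. There are only countably many eigenvalues, so $\mu$ is purely atomic on $I$. All spectral measures of $H$ are absolutely continuous with respect to $\mu$, which proves the first claim.

The decay estimate follows by applying Proposition~\ref{p:decay} to the real and imaginary parts of an eigenfunction and summing over $k\ge n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main1}]
By (B2), we can generate the bushes $\bb_t$, $t\ge1$, as follows. Each $t$ is marked independently with probability $2c$. A marked bush is a fair choice between $\bb^0$ and $\bb^1$, and an unmarked one is drawn from the remaining part of its law.

Divide the positive integers into blocks of length $\ell$. The fully marked blocks carry independent random words with $\nu=0$. Let $\G$ be generated by the marks and all bushes outside these blocks. The law of large numbers gives $t_n=O(n)$. By (B1) and the Borel--Cantelli lemma, $x_{t_n}$ has $e^{o(n)}$ descendants. So (S$_\ell$) holds, and Theorem~\ref{main3} gives pure point spectrum. It also gives exponential decay in $t$, since $t_n=O(n)$.

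It remains to check the two conditions for Kesten's tree. Let $Z$ be the size of the critical Galton--Watson tree and let $\xi_1,\xi_2,\dots$ be independent with the offspring law. The Otter--Dwass formula and the concentration inequality for sums of independent non-constant random variables give
\[
\PP(Z=n)=n^{-1}\PP(\xi_1+\dots+\xi_n=n-1)\le Cn^{-3/2}.
\]
Hence $\EE Z^{1/4}<\infty$. If the root of a bush $\bb$ has $K$ children, then $\EE(|\bb|^{1/4}\mid K)\le1+CK$. Jensen's inequality and the $L\log L$ condition yield
\[
\EE\log|\bb|\le4\,\EE\log(1+CK)<\infty .
\]
As the bushes are identically distributed, this implies (B1).

For (B2), note that $p_0>0$ and $p_k>0$ for some $k\ge2$. Let $\bb^0$ be a root with $k-1$ leaves. Let $\bb^1$ arise from $\bb^0$ by attaching $k$ leaves to one of these. Both shapes have positive probability, and their potentials differ by \eqref{e:moments}.
\end{proof}

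\begin{proof}[Proof of Theorem~\ref{main2}]
By Proposition~\ref{p:usf} and Theorem~\ref{main3}, the operator on the tree of the origin has pure point spectrum almost surely. For an eigenfunction with transcendental eigenvalue, the squared norm outside a ball of radius $Cn^A$ is at most $C'e^{-n/1000}$. This gives the stated bound for any $\alpha<1/A$. By translation invariance the same holds almost surely for the tree of every vertex of $\Z^d$, and $H$ is the direct sum over these trees.
\end{proof}

\end{document}
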